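# The quasineutral limit of the electron Vlasov–Poisson system in Sobolev regularity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We justify the quasineutral limit of the Vlasov–Poisson system for electrons, in every dimension, without assuming analyticity or zero temperature. We first prove local existence and uniqueness in Sobolev spaces, under a Penrose condition, for the limit equation, which is Brenier's kinetic incompressible Euler equation. We then prove convergence at rate $\varepsilon$ for as long as the limit remains regular and Penrose stable. The data may be ill-prepared, so that the electric field oscillates with amplitude and frequency $1/\varepsilon$. They may also carry a bounded measurable perturbation that is only polynomially small in Wasserstein distance.

## 1. Introduction

Let $d\ge1$, and give $\mathbb T^d=(\mathbb R/2\pi\mathbb Z)^d$ its normalized measure. For $g(x,v)$ put $\rho[g]=\int g\,dv$, $j[g]=\rho[vg]$ and $\Pi[g]=\rho[v\otimes v\,g]$. Electrons in a fixed ion background, with Debye length $\varepsilon$, obey
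$$
\partial_tf+v\cdot\nabla_xf-\nabla U\cdot\nabla_vf=0,\qquad-\varepsilon^2\Delta U=\rho[f]-1. \tag{VP}
$$
The formal limit as $\varepsilon\to0$ is the kinetic incompressible Euler equation [Br1],
$$
\partial_tF+v\cdot\nabla_xF-\nabla p\cdot\nabla_vF=0,\qquad \rho[F]=1. \tag{KIE}
$$
Here $-\Delta p=\nabla^2:\Pi[F]$, so the force is one derivative less regular than $F$.

### Previous results

The limit has been justified in the following settings; see [I2] for a recent survey.

* **Analytic data.** Grenier [G1] proved convergence and described the plasma oscillations.
* **Rough perturbations of analytic data.** Han-Kwan and Iacobelli [HI1, HI2] allowed perturbations that are exponentially or doubly exponentially small in Wasserstein distance. The double exponentials were reduced to single ones in [I1] and, for ions, in [GI].
* **Cold electrons.** Brenier [Br2] and Masmoudi [Ma] treated monokinetic limits.
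* **One dimension.** Han-Kwan and Hauray [HH] treated homogeneous symmetric one-bump limits. Grenier [G2] sketched an argument for one-bump data.

Near unstable profiles the limit fails, even for perturbations of size $\varepsilon^N$ in Sobolev norms [G2, HH], and (KIE) is ill-posed [HN, Ba]. The conjecture that Penrose stability [Pe] restores the limit goes back to [G2] and is stated in [HI1].

Han-Kwan and Rousset [HR] proved the conjecture for ions, with the screened equation $U-\varepsilon^2\Delta U=\rho-1$. There the Penrose condition is a uniform ellipticity condition. They left the electron case open. For electrons ellipticity fails for every profile, because the plasma carries waves of frequency $1/\varepsilon$ with arbitrarily weak damping.

### Results

For a profile $\mu(v)$ with $\int\mu=1$, and for $\operatorname{Re}\lambda>0$, $k\in\mathbb R^d$, define
$$
\kappa_\mu(\lambda,k)=\int\frac{\mu(v)\,dv}{(\lambda+ik\cdot v)^2}=\int_0^\infty re^{-\lambda r}\hat\mu(rk)\,dr,\qquad \Lambda=(|\lambda|^2+|k|^2)^{1/2}.
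$$
The dispersion relations at $\mu$ are $\kappa_\mu=0$ for (KIE) and $\varepsilon^2+\kappa_\mu=0$ for (VP). We call $\mu$ **stable** if there is $c_0>0$ such that, for all such $(\lambda,k)$,
$$
\text{(P0)}\quad|\kappa_\mu|\ge c_0\Lambda^{-2},\qquad\qquad\text{(P1)}\quad\kappa_\mu\notin(-\infty,0).
$$
Condition (P1) says only that (VP) has no growing mode. It imposes no damping rate.

Let $\|g\|_{\mathcal H^m}=\sum_{|\alpha|\le m}\|\langle v\rangle^m\partial^\alpha_{x,v}g\|_{L^2}$. For functions of equal mass, let $W_1(f,g)=\sup_{\operatorname{Lip}\Phi\le1}\iint\Phi\,(f-g)$. Pressures and potentials have zero mean.

**Theorem 1.** *There is $m_0=m_0(d)$ with the following property. Let $m\ge m_0$, and let $F^{in}\in\mathcal H^m$ satisfy $\rho[F^{in}]=1$, $\operatorname{div}j[F^{in}]=0$, and (P0) at every $x$. Then (KIE) has a unique solution with datum $F^{in}$ and*
$$F\in L^\infty(-T_0,T_0;\mathcal H^{m-1}),\qquad p\in L^2(-T_0,T_0;H^m).$$
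*The time $T_0>0$ depends only on $d,m,c_0,\|F^{in}\|_{\mathcal H^m}$. The solution satisfies (P0) with constant $c_0/2$.*

**Theorem 2.** *Let $(F,p)$ solve (KIE) on a compact interval $I$ containing $[0,T]$ in its interior. Assume that $F\in L^\infty(I;\mathcal H^{m_0})$ and that all profiles $F(t,x,\cdot)$ are stable with the same $c_0$. There are $T_1>0$, depending only on $d$, $c_0$ and this norm, and an integer $n$, depending only on $d$ and $L=\lceil T/T_1\rceil$, such that the following holds.*

*Suppose that $\|F\|_{L^\infty(I;\mathcal H^n)}+\|\chi^{in}\|_{H^n}+\|h\|_{\mathcal H^n}\le M$ and $\iint h=0$. Put*
$$
g^{in}(x,v)=F\big(0,x,v-\nabla\chi^{in}(x)\big)+\varepsilon h(x,v).
$$
*Let $f^{in}$ be any probability density with*
$$
f^{in}\le M\langle v\rangle^{-n},\qquad W_1(f^{in},g^{in})\le\varepsilon^n .
$$
*Then, for $\varepsilon\le\varepsilon_0$, (VP) has a unique solution with bounded density on $[0,T]$ and datum $f^{in}$. For $0\le t\le T$,*
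$$
W_1\big(f(t),F^\varepsilon(t)\big)+\big\|\varepsilon\nabla U(t)-\operatorname{Re}(e^{-it/\varepsilon}\nabla A(t))\big\|_{L^\infty}\le C\varepsilon, \tag{1.1}
$$
$$
\|f(t)-F^\varepsilon(t)\|_{L^\infty}\le C\big(\varepsilon+\|f^{in}-g^{in}\|_{L^\infty}\big). \tag{1.2}
$$
*Here $F^\varepsilon(t,x,v)=F\big(t,x,v-\operatorname{Im}(e^{-it/\varepsilon}\nabla A(t,x))\big)$ and, with $u=j[F]$,*
$$
\operatorname{div}\big(\partial_t\nabla A+(u\cdot\nabla)\nabla A\big)=0,\qquad A(0)=-\Delta^{-1}\rho[h]+i\chi^{in}. \tag{1.3}
$$
*The constants $\varepsilon_0,C$ depend only on $d,n,I,T,c_0,M$.*

The stability hypothesis can be checked on the initial datum in the following cases. A *marginal* of $\mu$ is a function $\mu_\xi(s)=\int_{\xi^\perp}\mu(s\xi+v')\,dv'$ with $|\xi|=1$.

**Proposition 3.** *Let $F^{in}\in\mathcal H^m$, $m\ge m_0$, satisfy $\rho[F^{in}]=1$ and $\operatorname{div}j[F^{in}]=0$. Assume one of the following.*

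1. *$F^{in}=\varphi(H(x,v))$, where $\varphi\ge0$ is nonincreasing, log-concave and zero on $[1,\infty)$, and $H\in C^2$ is uniformly convex in $v$.*
2. *$F^{in}>0$, and $|\nabla_v\log F^{in}+v/\vartheta|\le C$ and $|\nabla_x\log F^{in}|\le C\langle v\rangle$ for some constants $\vartheta,C>0$. Moreover, every marginal of every $F^{in}(x,\cdot)$ satisfies Penrose's criterion $\int\frac{\mu_\xi'(s)}{s-c}\,ds<0$ at each of its critical points $c$.*

*Then Theorem 1 applies, and the solution is stable, with a uniform $c_0$, on a neighbourhood of $t=0$.*

For such data in $\mathcal H^{n+1}$, with $n$ depending only on $d$, the quasineutral limit therefore holds on a time interval independent of $\varepsilon$. Case 2 includes all isothermal local Maxwellians with a divergence-free Sobolev velocity field.

**Comments.**

* The form of $g^{in}$ is general. Any probability density bounded in a high Sobolev norm, with $\rho-1=O(\varepsilon)$ in such a norm, can be written this way. Take $\Delta\chi^{in}=\operatorname{div}(j/\rho)$ and $F(0,x,v)=(g^{in}/\rho)(x,v+\nabla\chi^{in})$. Since the constants are uniform, $F,\chi^{in},h$ may depend on $\varepsilon$.
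* Stability cannot be dropped, by [HH, HN, Ba]. For stable limits, Theorem 2 replaces the exponential smallness required in [HI1, HI2, I1] by polynomial smallness, for perturbations obeying the stated pointwise bound.
* Unlike the condition for ions, (P1) is not open, and it need not propagate. Section 8 shows that Maxwellians with nonconstant temperature lose it instantly. This is why Theorem 2 assumes stability along the solution. We make no claim about convergence once stability is lost.

### Method

The main observation is that, for a stable profile, $\nu=\kappa^{-1/2}$ is holomorphic in $\lambda$ with positive real part. Herglotz's theorem then gives $\operatorname{Re}\nu\ge\operatorname{Re}\lambda$. Using $\nu$ as a multiplier in the sharp Gårding inequality yields an estimate uniform in $\varepsilon$ (Section 3).

The large oscillating field is removed by passing to a frame in which the density is constant (Section 5). This is in the spirit of [Da, BL]. A velocity averaging lemma then handles the rough perturbation (Section 7). From [HR] we take the space-time pseudodifferential viewpoint and the smoothing estimate in Lemma 4(a).

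## 2. Tools

Constants $C$ never depend on $\varepsilon$. They do not depend on the parameter $\gamma$ below until it is fixed.

In the proof of Theorem 2, *smooth* means that all derivatives of order at most $m$ are bounded, with weight $\langle v\rangle^m$ for distribution functions, for an $m$ that can be made as large as we wish by increasing $n$. We perform finitely many operations, each costing finitely many derivatives and moments, and we choose $n$ last. By the equation, $F$ and $p$ are smooth in time as well.

### 2.1 Norms and symbols

Let $\gamma\ge1$, $\lambda=\gamma+i\tau$, $|D|=\sqrt{-\Delta}$ and $\mathsf D=\partial_t+|D|$. The symbol of $\mathsf D$ satisfies $\Lambda\le|\lambda+|k||\le\sqrt2\Lambda$. For $s\in\mathbb Z$ put
$$
\|\phi\|_s=\|e^{-\gamma t}\mathsf D^s\phi\|_{L^2(\mathbb R\times\mathbb T^d)},\qquad\text{so that}\quad\|\phi\|_{s-1}\le\gamma^{-1}\|\phi\|_s .
$$
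We write $\|\phi\|_{s,t_1}$ when the integral is restricted to $t<t_1$.

An operator is *causal* if its output on $\{t<t_1\}$ depends only on its input there, for every $t_1$. The operators $\mathsf D^s$ are causal. A bound from $\|\cdot\|_s$ to $\|\cdot\|_{s'}$ for a causal operator implies the same bound for the restricted norms: replace $\phi$ by $\mathsf D^{-s}\mathbf 1_{t<t_1}\mathsf D^s\phi$. In particular, the identity $|D|\partial_t=(|D|\mathsf D^{-1})\partial_t^2-(\partial_t\mathsf D^{-1})\Delta$ gives
$$
\|\phi\|_{2,t_1}\le C\big(\|\partial_t^2\phi\|_{0,t_1}+\|\Delta\phi\|_{0,t_1}\big). \tag{2.1}
$$

We write $a\in S^m$ if $|\partial^\alpha_{t,x}\partial^\beta_{\tau,k}a|\le C\Lambda^{m-|\beta|}$ uniformly in $\gamma$. The operator $\operatorname{Op}(a)$ is defined by $\operatorname{Op}(a)e^{\lambda t+ik\cdot x}=a\,e^{\lambda t+ik\cdot x}$. We use three standard facts, for $a\in S^m$ and $b\in S^{m'}$.

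* $\operatorname{Op}(a)$ has order $m$, meaning that $\|\operatorname{Op}(a)\phi\|_s\le C\|\phi\|_{s+m}$.
* $\operatorname{Op}(a)\operatorname{Op}(b)-\operatorname{Op}(ab)$ has order $m+m'-1$.
* (Sharp Gårding.) If $\operatorname{Re}a\ge0$, then $\operatorname{Re}\langle\operatorname{Op}(a)\phi,\phi\rangle_0\ge-C\|\phi\|^2_{(m-1)/2}$.

Each involves only finitely many derivatives of the symbols. See [Hö, §§18.5–18.6], applied to the metric $dt^2+dx^2+\Lambda^{-2}(d\tau^2+dk^2)$, whose structure constants are independent of $\gamma$. The periodic statements follow from the Euclidean ones by using slowly varying cutoffs in $x$.

### 2.2 Averaging operators

For a kernel $G(t,r,x,v)$ define
$$
\mathcal K[G]\phi(t,x)=\int_0^\infty\!\!\int G(t,r,x,v)\,\phi(t-r,x-rv)\,dv\,dr,\qquad
[G]=\sup\sum_{|\alpha|\le d+5}\langle v\rangle^{d+2}|\partial_{x,v}^\alpha G| .
$$
These operators are causal. No regularity in $t$ is assumed.

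**Lemma 4.**

(a) *For $i=0,1$, $\ \|\mathcal K[r^iG]\phi\|_0\le C[G]\,\|(\gamma+|D|)^{-1-i}\phi\|_0$.*

(b) *Let $\mathsf N(k)$ be homogeneous of degree $0$ and smooth for $k\neq0$, with $\mathsf N(0)=0$. Then $\|[\mathsf N(D),\mathcal K[G]]\nabla\phi\|_0\le C\gamma^{-1}[G]\|\phi\|_0$.*

(c) *$\|\mathcal K[G]\phi\|_0\le C([G]+[\partial_rG])\|\phi\|_{-1}$.*

(d) *If $G|_{r=0}=0$, then $\|\mathcal K[G]\nabla\phi\|_0\le C[\partial_rG]\,\|\phi\|_{-1}$.*

*Proof.* Expand $G=\sum_le^{il\cdot x}G_l(t,r,v)$. The $k$-th Fourier coefficient of $\mathcal K[r^iG_l]\phi$ is $\int_0^\infty r^i\hat G_l(t,r,rk)\hat\phi(t-r,k)\,dr$. We have
$$
|\hat G_l(t,r,rk)|\le C[G]\langle l\rangle^{-d-2}\langle rk\rangle^{-3},\qquad\int_0^\infty r^ie^{-\gamma r}\langle rk\rangle^{-3}dr\le C(\gamma+|k|)^{-1-i}.
$$
Young's inequality and summation over $l$ give (a). This argument needs only the weight $\langle v\rangle^{d+1}$, so (a) also applies to $vG$. For (b), use in addition $|k|\,|\mathsf N(k+l)-\mathsf N(k)|\le C|l|$.

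Now write $\phi=\mathsf D\psi$. Integration by parts in $r$ gives
$$
\mathcal K[G]\phi=\psi\int G|_{r=0}\,dv+\mathcal K[\partial_rG]\psi-\mathcal K[vG]\cdot\nabla\psi+\mathcal K[G]|D|\psi ,
$$
and (c) follows from (a). For (d), apply this identity to $\nabla\phi$ and write $G=rG'$, where $[G']\le[\partial_rG]$. ∎

These operators arise from Duhamel's formula. Let $(X,V)(s;t,x,v)$ be the flow of $\dot X=V$, $\dot V=B(s,X,V)$, equal to $(x,v)$ at $s=t$. Suppose that $|\partial_vV-\mathrm{Id}|\le\frac12$ for $s,t\in[t_0,t_1]$. Then
$$v\mapsto\bar v=\int_0^1V(t-rs';t,x,v)\,ds'$$
is a diffeomorphism of $\mathbb R^d$, and $X(t-r)=x-r\bar v$. If $\phi=0$ for $t<t_0$, it follows that on $[t_0,t_1]$
$$
\int_{t_0}^t\!\int b(t,s,x,v)\,\phi(s,X(s))\,dv\,ds=\mathcal K[G]\phi,\qquad G(t,r,x,\bar v)=\frac{b(t,t-r,x,v)}{\det\partial_v\bar v}. \tag{2.2}
$$
We extend $G$ to be independent of $r$ for $r\ge t-t_0$, and take the supremum in $[G]$ over $t\in[t_0,t_1]$. Note that $\bar v=v$ at $r=0$.

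### 2.3 The dispersion symbol

Let $F(t,x,v)$ be sufficiently regular, with $\rho[F]=1$. Put $\kappa=\kappa_{F(t,x,\cdot)}$ and
$$K=\mathcal K[rF]=\operatorname{Op}(\kappa).$$

**Lemma 5.** *We have $\kappa\in S^{-2}$. Each seminorm is bounded linearly by a weighted norm of finitely many derivatives of $F$.*

*Proof.* The derivative $\partial^\alpha_{t,x}\partial_{\tau,k}^\beta\kappa$ has the form $\int_0^\infty e^{-\lambda r}r^{q-1}b(rk)\,dr$, where $q=2+|\beta|$ and $b$ is a derivative of $\hat F$. By scaling, this is $O(|k|^{-q})$. Integrating by parts $q$ times bounds it by
$$
|\lambda|^{-q}\Big((q-1)!\,|b(0)|+\int_0^\infty|\partial_r^q(r^{q-1}b(rk))|\,dr\Big).
$$
The last integral is invariant under dilations of $k$, hence bounded. ∎

For a polynomial $\Psi(v)$ we have
$$\mathcal K[\Psi\nabla_vF]\cdot\nabla=\operatorname{Op}(a_\Psi),\qquad a_\Psi=\int\frac{\Psi\; ik\cdot\nabla_vF}{\lambda+ik\cdot v}\,dv.$$
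Integration by parts in $v$, together with $\lambda a_\Psi+ik\cdot a_{v\Psi}=\int\Psi\,ik\cdot\nabla_vF\,dv$, gives
$$
a_1=-|k|^2\kappa,\qquad ik\cdot a_v=\lambda|k|^2\kappa,\qquad k\otimes k:a_{v\otimes v}=|k|^2(\lambda^2\kappa-1). \tag{2.3}
$$

## 3. An estimate uniform in the Debye length

Let $F$ be as in Theorem 2. Compose it in time with a smooth map $\mathbb R\to I$ that is the identity on $[0,T]$ and is constant near $\pm\infty$. This defines $\kappa$ and $K$ for all $t\in\mathbb R$, with stable profiles.

**Proposition 6.** *There are $\gamma_0,C$ such that, for $\gamma\ge\gamma_0$, $0<\varepsilon\le1$, and $\sigma\in L^2((t_0,t_1)\times\mathbb T^d)$ extended by zero,*
$$
\gamma\big(\|\sigma\|_{-1,t_1}+\varepsilon\|\sigma\|_{0,t_1}\big)\le C\|(\varepsilon^2+K)\sigma\|_{2,t_1}.
$$

*Proof.* **The multiplier.** By stability, $\kappa\notin(-\infty,0]$. The principal branch $\nu=\kappa^{-1/2}$ is therefore holomorphic in $\lambda$ and has positive real part. By (P0) and Lemma 5, $\nu\in S^1$.

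Fix $(t,x,k)$. Then $\nu/\lambda\to1$ as $\lambda\to+\infty$ along the real axis. By Herglotz's representation of positive harmonic functions on a half-plane, $\operatorname{Re}\nu$ equals $\operatorname{Re}\lambda$ plus the Poisson integral of a nonnegative measure. Hence
$$
\operatorname{Re}\nu\ge\gamma,\qquad\operatorname{Re}(\nu\kappa)=\operatorname{Re}\nu^{-1}=|\kappa|\operatorname{Re}\nu\ge c_0\gamma\Lambda^{-2}.
$$

**The estimate on $\mathbb R$.** Suppose that $\|\sigma\|_0<\infty$ and that $S=(\varepsilon^2+K)\sigma$ has $\|S\|_2<\infty$. Then $\|\sigma\|_2<\infty$, since $\varepsilon^2\sigma=S-K\sigma$. Apply the sharp Gårding inequality to $\nu-\gamma\in S^1$ and to $\nu\kappa-c_0\gamma\Lambda^{-2}\in S^{-1}$. Since $\operatorname{Op}(\nu)K-\operatorname{Op}(\nu\kappa)$ has order $-2$, we get
$$
\operatorname{Re}\langle\operatorname{Op}(\nu)S,\sigma\rangle_0\ge(\gamma-C)\varepsilon^2\|\sigma\|_0^2+(c_0\gamma-C)\|\sigma\|_{-1}^2 .
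$$
The left side is at most $C\|S\|_2\|\sigma\|_{-1}$. For $\gamma\ge\gamma_0$ this proves
$$
\gamma(\|\sigma\|_{-1}+\varepsilon\|\sigma\|_0)\le C\|S\|_2. \tag{3.1}
$$

**Restriction in time.** For any $\sigma$ with $\|\sigma\|_0<\infty$, apply (3.1) to $\sigma-\varepsilon^{-2}S$, whose image is $-\varepsilon^{-2}KS$. This gives $\|\sigma\|_0\le C\varepsilon^{-3}\|S\|_0$.

Thus the operators $e^{-\gamma t}(\varepsilon^2+K)e^{\gamma t}$ on $L^2((t_0,\infty)\times\mathbb T^d)$ are bounded below, uniformly for $\gamma\ge\gamma_0$. They depend norm-continuously on $\gamma$. They are invertible for very large $\gamma$, since $K$ has norm $O(\gamma^{-2})$. By the method of continuity they are all invertible.

Now take $\sigma$ as in the statement, with $\|S\|_{2,t_1}<\infty$. Solve
$$(\varepsilon^2+K)\sigma'=\mathsf D^{-2}\mathbf 1_{t<t_1}\mathsf D^2S$$
with $\sigma'$ supported in $t\ge t_0$. By Gronwall's lemma, $\sigma'=\sigma$ for $t<t_1$. Applying (3.1) to $\sigma'$ finishes the proof. ∎

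## 4. The limit equation

Let $\Psi=(1,v,v\otimes v)$, and define the Fourier multiplier of order zero
$$
\mathsf N(\rho,j,\Pi)=\Delta^{-1}\big(\nabla^2:\Pi-2|D|\operatorname{div}j-\Delta\rho\big).
$$
Let $F^p$ solve the linear Vlasov equation with force $-\nabla p$ and datum $F^{in}$. Its first two moment equations give $\mathsf D^2(\rho[F^p]-1)=\Delta\mathcal E(p)$, where
$$
\mathcal E(p)=p+\mathsf N\rho[\Psi F^p]+\Delta^{-1}\operatorname{div}\big((\rho[F^p]-1)\nabla p\big). \tag{4.1}
$$
Both $\rho[F^p]-1$ and its time derivative vanish initially. So (KIE) is equivalent to $\mathcal E(p)=0$. We put
$$\mathcal M[G]q=q+\mathsf N(\mathcal K[G]\cdot\nabla q).$$

**Lemma 7.** *Let $\mu(x,v)\in\mathcal H^{m_0-1}$ satisfy $\rho[\mu]=1$ and (P0). There are $\delta_0,C_0>0$, depending only on $d$, $c_0$ and the norm of $\mu$, with the following property. If $T\le1$ and $[G-\Psi\nabla_v\mu]\le\delta_0$, then $\mathcal M[G]$ is invertible on $L^2((0,T)\times\mathbb T^d)$, and its inverse has norm at most $C_0$.*

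*Proof.* By Lemma 4(a) and a Neumann series, it suffices to treat $G=\Psi\nabla_v\mu$. By (2.3), $1+\mathsf N(k)a_\Psi=\kappa\,(\lambda+|k|)^2$, also at $k=0$. Lemma 4(b) therefore gives $\mathcal M[G]=K\mathsf D^2+O(\gamma^{-1})$ in operator norm for $\|\cdot\|_0$.

By (P0), $1/\kappa\in S^2$. So $\operatorname{Op}(1/\kappa)$ inverts $K$ on both sides, up to errors of norm $O(\gamma^{-1})$. Hence $\mathcal M[G]$ has a uniformly bounded inverse for all large $\gamma$.

After a Laplace transform in $t$, $\mathcal M[G]$ is multiplication by a holomorphic operator-valued function. Its inverse is thus bounded and holomorphic on a right half-plane. By the Paley–Wiener theorem the inverse is causal, so it restricts to $(0,T)$. ∎

We also use the following fact. If an invertible operator on $L^2_tL^2_x$ has bounded iterated commutators with $\nabla_x$ up to order $m$, then so does its inverse. The operator is then invertible on $L^2_tH^m_x$. For $\mathcal K[G]$, these commutators are $\mathcal K[\partial_x^\alpha G]$.

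**Proof of Theorem 1.** By the symmetry $(t,v)\to(-t,-v)$, it suffices to work on $[0,T]$ with $T$ small. Let $\mathcal B$ be the unit ball of mean-zero functions in $L^2(0,T;H^m)$. It is complete for the norm $\|\cdot\|$ of $L^2_{t,x}$. Put $G^{in}=\Psi\nabla_vF^{in}$.

For $p\in\mathcal B$, the usual energy estimate bounds $F^p$ in $L^\infty\mathcal H^{m-1}$. The equation then gives $F^p-F^{in}=O(T^{1/2})$ in $\mathcal H^{m-2}$. Also $V-v$ and $X-x+(t-s)v$ are $O(T^{1/2})$. If $m_0$ is large, this holds with all the derivatives needed to estimate the kernels in (2.2).

*Step 1: top-order derivatives.* Let $\mathbf F$ be the vector of all $\partial^\beta_{x,v}F^p$ with $|\beta|=m$. It satisfies
$$
(\partial_t+v\cdot\nabla_x-\nabla p\cdot\nabla_v)\mathbf F=\mathbf A\mathbf F+\mathbf b+\mathbf r .
$$
The matrix $\mathbf A$ is affine in $\nabla^2p$. The component $\mathbf b_\beta$ is $\nabla\partial^\beta p\cdot\nabla_vF^p$, which vanishes if $\beta$ contains a $v$-derivative. The components of $\mathbf r$ are sums of terms $\nabla\partial^{\beta'}p\cdot\nabla_v\partial^{\beta-\beta'}F^p$ with $2\le|\beta'|\le m-1$.

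In these terms the two factors have Sobolev exponents in $x$ adding up to $m-3>d/2$. So $\langle v\rangle^{m-1}\mathbf r$ is bounded in $L^2_{t,x,v}$.

The propagator of $\mathbf A$ along characteristics is $\mathrm{Id}+O(T^{1/2})$, again with the required derivatives. In Duhamel's formula, the moments generated by $\mathbf F(0)$ and $\mathbf r$ are bounded in $L^\infty_tL^2_x$. By (2.2), the contribution of $\mathbf b$ to $\partial_x^\alpha\rho[\Psi F^p]$, $|\alpha|=m$, is
$$\sum_{|\beta|=m}\mathcal K[G_{\alpha\beta}]\cdot\nabla\partial_x^\beta p,\qquad[G_{\alpha\beta}-\delta_{\alpha\beta}G^{in}]\le CT^{1/2}.$$
Lemma 4(a) gives, first for smooth $p,F^{in}$ and then by approximation,
$$
\|\partial_x^\alpha\rho[\Psi F^p]-\mathcal K[G^{in}]\cdot\nabla\partial_x^\alpha p\|\le CT^{1/2}.
$$
In particular $j[F^p]$ is bounded in $L^2H^m$. The continuity equation then gives $\|\rho[F^p]-1\|_{L^\infty H^{m-1}}\le CT^{1/2}$. Consequently
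$$
\|\partial_x^\alpha\mathcal E(p)-\mathcal M[G^{in}]\partial_x^\alpha p\|\le CT^{1/2},\qquad|\alpha|=m. \tag{4.2}
$$

*Step 2: differences.* Let $q=p_1-p_2$ and $g=F^{p_1}-F^{p_2}$. Then $g$ is transported by the flow of $p_1$, with source $\nabla q\cdot\nabla_vF^{p_2}$. Hence $\rho[\Psi g]=\mathcal K[G]\cdot\nabla q$ with $[G-G^{in}]\le CT^{1/2}$.

The continuity equation gives $\|\rho[g]\|_{L^\infty H^{-1}}\le CT^{1/2}\|q\|$. So $(\rho[F^{p_1}]-1)\nabla q+\rho[g]\nabla p_2$ is $O(T^{1/2}\|q\|)$ in $L^2H^{-1}$. Therefore
$$
\|\mathcal E(p_1)-\mathcal E(p_2)-\mathcal M[G^{in}]q\|\le CT^{1/2}\|q\|. \tag{4.3}
$$

*Step 3: fixed point.* Mollify $G^{in}$ in $x$ at scale $\delta$ to obtain $G^\delta$, with $[G^\delta-G^{in}]\le C\delta$. For small $\delta$, $\mathcal M[G^\delta]$ is invertible on $L^2H^m$. Define
$$\Gamma p=p-\mathcal M[G^\delta]^{-1}\mathcal E(p).$$
For $|\alpha|=m$, Minkowski's inequality gives $\|[\partial_x^\alpha,\mathcal M[G^\delta]]q\|\le C_\delta T\|q\|_{L^2H^m}$, since at most $m$ derivatives fall on $q$. Apply $\partial^\alpha_x$ to $\mathcal M[G^\delta]\Gamma p=\mathcal M[G^\delta]p-\mathcal E(p)$. By (4.2) and Lemma 7,
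$$
\|\Gamma p\|_{L^2H^m}\le C(\delta+T^{1/2})+C_\delta T\big(1+\|\Gamma p\|_{L^2H^m}\big).
$$
By (4.3), the Lipschitz constant of $\Gamma$ for $\|\cdot\|$ is at most $C(\delta+T^{1/2})$. Choose first $\delta$ and then $T$ small. Then $\Gamma$ is a contraction of $\mathcal B$, and its fixed point solves (KIE).

Lemma 5, applied to $F(t)-F^{in}$, shows that (P0) persists. For uniqueness, restart the contraction with $m-1$ in place of $m$, at the last time up to which two solutions agree. Both pressures lie in the unit ball on a short interval, so they agree there too. ∎

From now on $(F,p)$ is as in Theorem 2. We take $T_1$ small enough for the next lemma, and so that the flow of $-\nabla p$ satisfies $|\partial_vV-\mathrm{Id}|\le\frac14$ for $|t-s|\le T_1$.

**Lemma 8.** *Let $S$ and $g^0$ be smooth, with $\rho[S]=0$ and $\rho[g^0]=\operatorname{div}j[g^0]=0$. Then the problem*
$$
(\partial_t+v\cdot\nabla_x-\nabla p\cdot\nabla_v)g=\nabla q\cdot\nabla_vF+S,\qquad\rho[g]=0,\qquad g(0)=g^0
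$$
*has a smooth solution $(g,q)$ on $[0,T]$, and $\operatorname{div}j[g]=0$.*

*Proof.* As in (4.1), the constraint is equivalent to
$$
q+\mathsf N\rho[\Psi g]+\Delta^{-1}\operatorname{div}\big(\rho[g]\nabla p-j[S]\big)=0 .
$$
On $[0,T_1]$, (2.2) gives $\rho[\Psi g]=\mathcal K[G]\cdot\nabla q$ plus known smooth terms. The kernel is smooth in $x$ and satisfies $[G-\Psi\nabla_vF(0)]\le CT_1$.

In the last term, substitute $\rho[g]=-\int_0^t\operatorname{div}j[g]$. The resulting operator on $q$ has norm $O(T_1)$ on $L^2_{t,x}$. These constants depend only on $d$ and $\|F\|_{L^\infty\mathcal H^{m_0}}$. So Lemma 7 solves the equation in $L^2$ if $T_1$ is small.

The iterated commutators with $\nabla_x$ are bounded, so $q$ is smooth in $x$. The transport equation and the identity $-\Delta q=\nabla^2:\Pi[g]-\operatorname{div}j[S]$ give smoothness in all variables. Repeat the argument $L$ times. ∎

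## 5. The oscillating frame and an approximate solution

### 5.1 Change of variables

Given $\psi(t,y)$, set $\chi=\varepsilon\partial_t\psi$, $\mathsf J=\mathrm{Id}+\varepsilon\nabla^2\psi$ and $\mathsf a=(\det\mathsf J)\mathsf J^{-2}$. Use the coordinates
$$
x=\Theta(t,y)=y+\varepsilon\nabla\psi,\qquad v=\mathsf Jw+\nabla\chi,
$$
and put $\tilde f(t,y,w)=(\det\mathsf J)^2f(t,x,v)$ and $\tilde U=U\circ\Theta$. Differentiating $X=\Theta(t,Y)$ twice shows that (VP) is equivalent to
$$
\partial_t\tilde f+w\cdot\nabla_y\tilde f+\operatorname{div}_w(B\tilde f)=0,\qquad-\varepsilon^2\operatorname{div}(\mathsf a\nabla\tilde U)=\rho[\tilde f]-\det\mathsf J, \tag{5.1}
$$
$$
B=-\mathsf J^{-1}\big(\mathsf J^{-1}\nabla\tilde U+\partial_t\nabla\chi+2\nabla^2\chi\,w+\varepsilon\nabla^3\psi[w,w]\big). \tag{5.2}
$$

We look for $\psi$ such that $\rho[\tilde f]=1$. Up to an irrelevant function of $t$ in $\tilde U$, write
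$$
\tilde U=\psi/\varepsilon+\tfrac12|\nabla\psi|^2+\omega,\qquad P=\partial_t\chi+\psi/\varepsilon+\omega,\qquad z=\psi+i\chi .
$$
Then $\nabla\tilde U=\varepsilon^{-1}\mathsf J\nabla\psi+\nabla\omega$. The problem becomes the kinetic equation in (5.1), the constraint $\rho[\tilde f]=1$, and
$$
B=-\mathsf J^{-1}\big(\nabla P+(\mathsf J^{-1}-\mathrm{Id})\nabla\omega+2\nabla^2\chi\,w+\varepsilon\nabla^3\psi[w,w]\big), \tag{5.3}
$$
$$
\partial_tz+iz/\varepsilon=i(P-\omega),\qquad
\operatorname{div}(\mathsf a\nabla\omega)=\varepsilon^{-2}\big(\det\mathsf J-1-\varepsilon\operatorname{div}(\mathsf a\mathsf J\nabla\psi)\big). \tag{5.4}
$$
The last right side has zero mean and is polynomial in $\varepsilon$. At $\varepsilon=0$ it is a quadratic form in $\psi$. The only singular term left is $iz/\varepsilon$.

### 5.2 Formal solution

**Lemma 9.** *To any finite order, this system has a formal solution*
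$$(\tilde f,P,z,\omega)=\sum_{l\ge0}\varepsilon^l(F_l,P_l,z_l,\omega_l)(t,t/\varepsilon,\cdot)$$
*whose initial value is the Taylor expansion of the transform of $g^{in}$. The coefficients are smooth, and they are trigonometric polynomials in $\theta=t/\varepsilon$. Moreover $F_0=F$, the $\theta$-mean of $P_0$ is $p$, and $z_0=Ae^{-i\theta}$ with $A$ given by (1.3).*

*Proof.* **Initial values.** Treat $\chi^{in}$ and $h$ as fixed functions. The transform $\tilde g^{in}$ has moments
$$
\rho[\tilde g^{in}]=\det\mathsf J\,(1+\varepsilon\rho[h]\circ\Theta),\qquad j[\tilde g^{in}]=\det\mathsf J\;\mathsf J^{-1}\big(j[g^{in}]\circ\Theta-(\rho[g^{in}]\circ\Theta)\nabla\chi\big).
$$
Insert $\psi=\sum\varepsilon^l\psi_l^{in}$ and $\chi=\sum\varepsilon^l\chi_l^{in}$.

At order $l+1$, the condition $\rho[\tilde g^{in}]=1$ prescribes $\Delta\psi_l^{in}$ in terms of earlier coefficients. The prescribed function has zero mean, because the total mass is $1$ for every $\psi$. At order $l$, the condition $\operatorname{div}j[\tilde g^{in}]=0$ prescribes $\Delta\chi_l^{in}$ as a known divergence.

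This determines initial values for all $z_l$ and $F_l$, with $z_0(0)=A(0)$. At $t=\theta=0$ they satisfy
$$
\rho[F_l]=\delta_{l0},\qquad\operatorname{div}j[F_l]=0. \tag{5.5}
$$

**The hierarchy.** By (5.3), the coefficient of order $l$ in $B$ is
$$B_l=-\nabla P_l-2\nabla^2\chi_l\,w+B_l',$$
where $B'_l$ depends only on lower orders and $B_0'=0$. We must satisfy (5.5) and
$$
\partial_\theta F_{l+1}+(\partial_t+w\cdot\nabla_y)F_l+\operatorname{div}_w\sum_{l'=0}^lB_{l'}F_{l-l'}=0, \tag{5.6}
$$
$$
(\partial_\theta+i)z_{l+1}+\partial_tz_l=i(P_l-\omega_l). \tag{5.7}
$$
A bar denotes the mean in $\theta$ and a star the remainder. Write $z_l=A_le^{-i\theta}+z_l^\sharp$, where $z_l^\sharp$ has no $e^{-i\theta}$ mode.

Suppose that all lower orders are known, as well as $z_l^\sharp$ and $F_l^*$, with $\rho[F^*_l]=\operatorname{div}j[F_l^*]=0$. The induction starts from $F_0^*=z_0^\sharp=0$.

*(i) The mean part.* For $l=0$, the mean of (5.6) is (KIE), and we take $(\bar F_0,\bar P_0)=(F,p)$. For $l\ge1$ it is the equation of Lemma 8 for $(\bar F_l,\bar P_l)$. The source is a known $w$-divergence, because $F_l^*$ and $\bar\chi_l$ are known. We solve it, taking for $\bar F_l(0)$ the prescribed initial value minus $F_l^*|_{t=\theta=0}$. Now $F_l$ is known and satisfies (5.5).

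*(ii) The oscillating pressure.* The oscillating part of (5.6) will define $F_{l+1}^*$. By (5.5), $\rho[F_{l+1}^*]=0$ automatically. The condition $\operatorname{div}j[F^*_{l+1}]=0$ is equivalent to
$$
\Big(\nabla^2:\Pi[F_l]-\operatorname{div}\sum_{l'}\rho[B_{l'}F_{l-l'}]\Big)^*=0 .
$$
Only the term $l'=l$ is not yet known. So the condition reads
$$
P_l^*=-2\mathcal L\operatorname{Im}(A_le^{-i\theta})+\text{known},\qquad\mathcal L=\Delta^{-1}\operatorname{div}\,(u\cdot\nabla)\nabla .
$$

*(iii) The envelope.* The unknown $A_l$ enters $\omega_l$ only through a bilinear expression in $\psi_0$ and $\operatorname{Re}(A_le^{-i\theta})$. This expression has only the modes $0,\pm2$. The $e^{-i\theta}$ mode of (5.7) is therefore
$$\partial_tA_l+\mathcal LA_l=\text{known}.$$
For $l=0$ the right side vanishes, which gives (1.3). Integration by parts shows that $|\operatorname{Re}\langle\nabla\mathcal LA,\nabla A\rangle_{H^m}|\le C\|\nabla A\|_{H^m}^2$. So Galerkin approximation gives a smooth solution on $[0,T]$. We choose $A_l(0)$ to match the prescribed initial value of $z_l$.

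Now $z_l,P_l,\omega_l$ and $F_{l+1}^*$ are determined. The other modes of (5.7) give $z_{l+1}^\sharp$. This closes the induction. ∎

### 5.3 Truncation and characteristics

Fix a large integer $N$, and put $R=\varepsilon^{-1/4}$ and $\delta=\varepsilon^N$. Let $0\le\zeta\le1$ be a smooth cutoff, equal to $1$ for $|w|\le1$ and to $0$ for $|w|\ge2$.

From now on the frame is fixed by $\psi=\sum_{l\le N}\varepsilon^l\psi_l$ and $\chi=\varepsilon\partial_t\psi$. Define
$$
F_{\rm a}=\zeta(w/R)\sum_{l\le N}\varepsilon^lF_l,\qquad\tilde U_{\rm a}=\psi/\varepsilon+\tfrac12|\nabla\psi|^2+\sum_{l\le N}\varepsilon^l\omega_l ,
$$
and let $B_{\rm a}$ be given by (5.2) with $\tilde U=\tilde U_{\rm a}$. By (5.7), $\chi$ and $B_{\rm a}$ agree with their formal expansions up to $O(\delta)$ and $O(\delta\langle w\rangle^2)$ respectively. The cutoff costs $O(\delta)$ if $n$ is large.

Consequently, with any fixed number of $(y,w)$-derivatives and weights in $w$,
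$$
F_{\rm a}=F+O(\varepsilon),\qquad\partial_tF_{\rm a}=O(1),\qquad\mathsf J=\mathrm{Id}+O(\varepsilon),\qquad\partial_t\mathsf J=O(1). \tag{5.8}
$$
In the same sense, the following three errors are $O(\delta)$:
$$
\begin{gathered}
S_{\rm a}=(\partial_t+w\cdot\nabla_y)F_{\rm a}+\operatorname{div}_w(B_{\rm a}F_{\rm a}),\\
r_{\rm a}=\rho[F_{\rm a}]-\det\mathsf J+\varepsilon^2\operatorname{div}(\mathsf a\nabla\tilde U_{\rm a}),\qquad
F_{\rm a}(0)-\zeta(w/R)\tilde g^{in}.
\end{gathered} \tag{5.9}
$$

We modify the force at large velocities:
$$
\hat B=-\nabla p+\zeta(w/4R)(B_{\rm a}+\nabla p),\qquad\mathcal Tg=\partial_tg+w\cdot\nabla_yg+\operatorname{div}_w(\hat Bg).
$$
Thus $\hat B=B_{\rm a}$ for $|w|\le4R$. The field $\hat B$ and its $(y,w)$-derivatives are $O(\langle w\rangle)$, and $\operatorname{div}_w\hat B=O(1)$. Let $Z=(Y,W)(s;t,y,w)$ be the corresponding flow.

**Lemma 10.** *For $s,t\in[0,T]$, $Z$ differs from the flow of $-\nabla p$ by $O(\varepsilon^{1/2})$, with any fixed number of $(y,w)$-derivatives. If a force $E$ with $\int\|E\|_{L^\infty}dt\le C$ is added to $\hat B$, velocities change by $O(1)$ along trajectories.*

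*Proof.* We have $B_{\rm a}+\nabla p=B_0^*(t,t/\varepsilon,y,w)+O(\varepsilon\langle w\rangle^2)$, where $B^*_0$ is affine in $w$ and has zero mean in $\theta$. Put
$$Q=\zeta(w/4R)\,\partial_\theta^{-1}B_0^*\big|_{\theta=t/\varepsilon},\qquad w'=w-\varepsilon Q.$$
This change of variables is $O(\varepsilon R)$-close to the identity, with derivatives. It transforms the characteristic system into
$$
\dot y=w'+O(\varepsilon R),\qquad\dot w'=-\nabla p+O(\varepsilon R^2),
$$
again with derivatives. Since $\varepsilon R^2=\varepsilon^{1/2}$, Gronwall's lemma gives the first claim. An additional force adds $O(|E|)$ to $\dot w'$, which gives the second. ∎

In particular, for small $\varepsilon$, formula (2.2) applies to $Z$ on intervals of length $T_1$.

## 6. Linear stability of the approximate solution

For $\sigma(t,y)$ with zero spatial mean, define $\phi$, $g$ and $\mathcal R\sigma$ by
$$
-\operatorname{div}(\mathsf a\nabla\phi)=\sigma,\qquad\mathcal Tg=\mathsf J^{-2}\nabla\phi\cdot\nabla_wF_{\rm a},\quad g(0)=0,\qquad\mathcal R\sigma=-\rho[g].
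$$
The operator $\mathcal R$ is causal, and its values have zero mean. Duhamel's formula and Lemma 10 bound $\langle w\rangle^dg$ in $L^\infty_tL^2_{y,w}$ by $C\|\nabla\phi\|_{L^2L^2}$. Hence
$$
\|\mathcal R\sigma\|_{L^2L^2}\le C\|\sigma\|_{L^2H^{-1}}. \tag{6.1}
$$

**Proposition 11.** *For small $\varepsilon$, on any interval $(0,t_*)\subset(0,T)$,*
$$
\|\sigma\|_{L^2H^{-1}}\le C\varepsilon^{-5L}\|(\varepsilon^2+\mathcal R)\sigma\|_{L^2H^{-1}} .
$$

*Proof.* In Steps 1 and 2 we work on an interval $(t_0,t_1)$ of length at most $T_1$, with $\sigma=0$ before $t_0$.

*Step 1: comparison with $K$.* Let $\sigma\in L^2L^2$ and $\mathcal N=\|\sigma\|_{-1,t_1}+\varepsilon\|\sigma\|_{0,t_1}$. We claim that
$$
\|\mathcal R\sigma-K\sigma\|_{2,t_1}\le C\mathcal N, \tag{6.2}
$$
with $C$ independent of $\gamma$ and $\varepsilon$. Below, $O(\mathcal N)$ refers to the norm $\|\cdot\|_{0,t_1}$.

Since $\mathsf a=\mathrm{Id}+O(\varepsilon)$, elliptic regularity gives
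$$
\Delta\phi+\sigma=O(\mathcal N),\qquad\|\nabla\phi\|_{-1,t_1}+\|\nabla^2\phi\|_{-1,t_1}+\varepsilon\|\nabla^2\phi\|_{0,t_1}\le C\mathcal N. \tag{6.3}
$$
Duhamel's formula reads
$$
g(t)=\int_{t_0}^t\det DZ(s;t)\,\big(\mathsf J^{-2}\nabla_wF_{\rm a}\cdot\nabla\phi\big)(s,Z(s;t))\,ds .
$$
Let $\Psi$ be one of $1$, $w_iw_j$ or $\hat B_i(t,y,w)$. By (2.2), $\rho[\Psi g]=\mathcal K[G_\Psi]\cdot\nabla\phi$.

The norms $[\partial_y^\alpha G_\Psi]$ and $[\partial_r\partial_y^\alpha G_\Psi]$, $|\alpha|\le2$, are bounded uniformly in $\varepsilon$. Indeed, $\partial_r$ falls on $F_{\rm a}$, on $\mathsf J$, or on the flow and its phase-space derivatives. These terms are controlled by (5.8), Lemma 10 and $\partial_sZ=(W,\hat B(s,Z))$. No time derivative of $\hat B$ occurs.

At $r=0$ the kernel equals $\Psi\,\mathsf J^{-2}\nabla_wF_{\rm a}$. By (5.8),
$$
G_\Psi=\Psi\nabla_wF+\varepsilon G'+G'',\qquad G''|_{r=0}=0,\qquad[G']+[\partial_rG'']\le C .
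$$

Now apply $\partial^\alpha_y$, with $|\alpha|=2$, to $\rho[\Psi g]$. Terms in which a derivative falls on the kernel are $O(\mathcal N)$ by Lemma 4(c) and (6.3). When both derivatives fall on $\phi$, the contribution of $\varepsilon G'$ is $O(\mathcal N)$ by Lemma 4(a), and that of $G''$ is $O(\mathcal N)$ by Lemma 4(d). Thus
$$
\partial_y^\alpha\rho[\Psi g]=\operatorname{Op}(a_\Psi)\partial_y^\alpha\phi+O(\mathcal N),\qquad\Psi\in\{1,w_iw_j\}. \tag{6.4}
$$
Lemma 4(c) also gives $\operatorname{div}\rho[\hat Bg]=O(\mathcal N)$.

The moment equations for $g$ yield
$$
\partial_t^2\rho[g]=\nabla^2:\Pi[g]-\operatorname{div}\rho[\hat Bg]+\operatorname{div}\big(\rho[F_{\rm a}]\mathsf J^{-2}\nabla\phi\big).
$$
The last term is $\Delta\phi+O(\mathcal N)$. By (6.4) and (2.3),
$$
\partial_t^2\rho[g]=K\partial_t^2\Delta\phi+O(\mathcal N),\qquad\Delta\rho[g]=K\Delta\Delta\phi+O(\mathcal N).
$$
The commutators $[\partial_t^2,K]$ and $[\Delta,K]$ are causal and have order $-1$. So (2.1) gives $\|\rho[g]-K\Delta\phi\|_{2,t_1}\le C\mathcal N$. Finally $\|K(\Delta\phi+\sigma)\|_{2,t_1}\le C\mathcal N$ by (6.3). This proves (6.2).

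*Step 2: one interval.* Combine (6.2) with Proposition 6, and fix $\gamma$ large enough to absorb $C\mathcal N$. This gives
$$
\varepsilon\|\sigma\|_{0,t_1}\le C\|(\varepsilon^2+\mathcal R)\sigma\|_{2,t_1},\qquad\|\mathcal R\sigma\|_{2,t_1}\le C\|\sigma\|_{0,t_1}. \tag{6.5}
$$
Now let $\sigma\in L^2H^{-1}$ and $S=(\varepsilon^2+\mathcal R)\sigma$. Then
$$
\sigma=\varepsilon^{-2}S-\varepsilon^{-4}\mathcal RS+\sigma',\qquad\sigma'=\varepsilon^{-4}\mathcal R^2\sigma\in L^2L^2,\qquad(\varepsilon^2+\mathcal R)\sigma'=\varepsilon^{-4}\mathcal R^2S .
$$
By (6.5) and (6.1), $\|\sigma\|_{L^2H^{-1}}\le C\varepsilon^{-5}\|S\|_{L^2H^{-1}}$.

*Step 3: iteration.* Split $(0,t_*)$ into at most $L$ such intervals. On each one, move the contribution of the earlier intervals to the right side and bound it by (6.1). ∎

## 7. Proof of Theorem 2

In this section $c$ denotes exponents depending only on $d$. Put
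$$\eta=\varepsilon^\ell,\qquad d'=d+2,\qquad b=1/(4d'+1).$$
We choose $\ell\ge2$, then $N\ge\ell$, and finally $n\ge N$, all depending only on $d$ and $L$. Let $\|\cdot\|_*$ be the norm dual to $W^{1,\infty}_{y,w}$.

We use the averaging lemma of DiPerna and Lions [DL] in the following form. Suppose that $(\partial_t+w\cdot\nabla_y)q=q_0+\operatorname{div}_wq_1$ on $(0,t_*)$, with all functions supported in $|w|\le4R$. Then
$$
\|\rho[q]\|_{L^2H^{1/4}}\le CR^{d/2}\big(\|q(0)\|_{L^2}+\|q\|_{L^2}+\|q_0\|_{L^2}+\|q_1\|_{L^2}\big). \tag{7.1}
$$
To check this form, fix a mode $k\ne0$ and add $\beta\hat q$ to both sides, with $\beta=|k|^{1/2}$. Extend the right side by zero and take the Fourier transform in $t$. The source terms are bounded by Cauchy–Schwarz, using
$$\int_{|w|\le4R}|\beta+i(\tau+k\cdot w)|^{-2l}dw\le CR^{d-1}|k|^{-1}\beta^{1-2l},\qquad l=1,2.$$
The initial term gains $|k|^{-1/2}$ by Plancherel's theorem in the direction of $k$.

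**Step 0: reduction to classical solutions.** It suffices to prove the estimates for $f^{in}\in C_c^\infty$, allowing an extra factor $2$ in the hypotheses on $f^{in}$. Indeed, for fixed $\varepsilon$ we can mollify, truncate and normalize the datum. The bounds below control the densities and currents uniformly. The fields are therefore compact in $C^0$, and the estimates pass to a weak solution with bounded density. Such a solution is unique by Loeper's theorem [Lo]; see [HI2, I1] for the torus.

For $C_c^\infty$ data, a classical solution exists and continues as long as $\int\|\nabla U\|_{L^\infty}dt$ is finite. This is the standard local theory; see for example [Re].

**Step 1: the bootstrap.** In the frame of Section 5.3, write
$$
\tilde U=\tilde U_{\rm a}+\phi,\qquad\sigma=-\operatorname{div}(\mathsf a\nabla\phi),\qquad E=-\mathsf J^{-2}\nabla\phi .
$$
By (5.2), the true acceleration is $B_{\rm a}+E$. We work on any interval of existence $[0,t_*]\subset[0,T]$ on which
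$$
\int_0^{t_*}\|\nabla\phi\|_{L^\infty}dt\le\eta. \tag{7.2}
$$

Split $\tilde f=F^{\rm core}+F^{\rm tail}$ by transporting $\zeta(w/R)\tilde f^{in}$ and $(1-\zeta(w/R))\tilde f^{in}$ with the true flow.

In the original variables, the tail is initially at most $CR^{d'-n}\langle v\rangle^{-d'}$, and velocities change by at most $C/\varepsilon$. So for large $n$ the tail stays below
$$
C\varepsilon^{-d'}R^{d'-n}\langle v\rangle^{-d'}\le C\delta\langle v\rangle^{-d'}. \tag{7.3}
$$

By Lemma 10, the core stays in $|w|\le3R$, where $\hat B=B_{\rm a}$. The difference $g=F^{\rm core}-F_{\rm a}$ is supported there and satisfies $|g|\le C$. It solves
$$
\mathcal Tg=-\operatorname{div}_w(EF^{\rm core})-S_{\rm a},\qquad\varepsilon^2\sigma=\rho[g]+\rho[F^{\rm tail}]+r_{\rm a}. \tag{7.4}
$$
The change of variables is uniformly bi-Lipschitz on $|w|\le8R$. So the Wasserstein hypothesis and (5.9) give $\|g(0)\|_*\le C\delta$. The flow $Z$ is uniformly Lipschitz and $\|F^{\rm core}\|_{L^1}\le1$. Hence (7.2), (7.4) and elliptic regularity imply
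$$
\|g(t)\|_*\le C\eta,\qquad\|\sigma(t)\|_{L^\infty}+\|\nabla\phi(t)\|_{C^{1/2}}\le C\varepsilon^{-c}. \tag{7.5}
$$

**Step 2: the moments of $g$ are strongly small.** Let $\Phi(t,y,w)$ have $W^{1,\infty}$ norm $O(R)$ on $|w|\le4R$. By (7.4) and (7.5), the estimate (7.1) applies to $\Phi g$ and gives $\|\rho[\Phi g]\|_{L^2H^{1/4}}\le C\varepsilon^{-c}$.

Since $H^{d'}\subset W^{1,\infty}$, (7.5) also gives $\|\rho[\Phi g]\|_{L^\infty H^{-d'}}\le CR\eta$. By interpolation,
$$
\|\rho[\Phi g]\|_{L^2L^2}\le C\varepsilon^{-c}\eta^b. \tag{7.6}
$$

**Step 3: the equation for $\sigma$.** Write $g=g_1+g_2+g_3$, where
$$
\mathcal Tg_1=-\operatorname{div}_w(EF_{\rm a}),\qquad\mathcal Tg_2=-S_{\rm a},\qquad\mathcal Tg_3=-\operatorname{div}_w(Eg),
$$
with $g_2(0)=g(0)$ and $g_1(0)=g_3(0)=0$. All three are supported in $|w|\le4R$. Since $\rho[g_1]=-\mathcal R\sigma$,
$$
(\varepsilon^2+\mathcal R)\sigma=\rho[g_2]+\rho[g_3]+\rho[F^{\rm tail}]+r_{\rm a}. \tag{7.7}
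$$
The last two terms are $O(\delta)$. We have $\|g_2\|_*\le C\delta$ and $|g_2|\le C$. Interpolation between $H^{-d'}$ and $L^2$ then gives
$$
\|\rho[g_2]\|_{L^2H^{-1}}\le C\varepsilon^{-c}\delta^{1/d'}. \tag{7.8}
$$

To treat $g_3$, define a phase-space vector field $\mathbf H=(\mathbf H_y,\mathbf H_w)$ by its action on test fields $\mathbf\Phi$:
$$
\iint\mathbf H(t)\cdot\mathbf\Phi=-\int_0^t\!\!\iint g(s)\,\big(\partial_wZ(t;s)E(s)\big)\cdot\mathbf\Phi(Z(t;s))\,dy\,dw\,ds .
$$
Duhamel's formula says that $g_3=\operatorname{div}_{y,w}\mathbf H$. Hence $\rho[g_3]=\operatorname{div}\rho[\mathbf H_y]$. We bound $\rho[\mathbf H_y]$ in two norms.

First, Lemma 10 gives $\|\mathbf H\|_{L^\infty L^2}\le C\varepsilon^{-c}\|E\|_{L^2L^2}$. Since $\partial_t\partial_wY=\partial_wW$, and $\partial_wY=0$ at $t=s$, we also have $\mathcal T\mathbf H_y=\mathbf H_w$ and $\mathbf H_y(0)=0$. So (7.1) yields
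$$
\|\rho[\mathbf H_y]\|_{L^2H^{1/4}}\le C\varepsilon^{-c}\|E\|_{L^2L^2}.
$$

Second, let $\xi(y)$ be a vector field with $\|\xi\|_{H^{d'}}\le1$. Then
$$
\int\rho[\mathbf H_y](t)\cdot\xi\,dy=-\int_0^t\!\!\int E\cdot\rho[\Phi g]\,dy\,ds,\qquad\Phi(s)=\partial_wY(t;s)^{\mathsf T}\,\xi(Y(t;s)).
$$
This $\Phi$ is admissible in Step 2, by Lemma 10 and the identity $\partial_sY(t;s)=-(w,\hat B)\cdot\nabla_{y,w}Y(t;s)$. Therefore
$$
\|\rho[\mathbf H_y]\|_{L^\infty H^{-d'}}\le C\varepsilon^{-c}\eta^b\|E\|_{L^2L^2}.
$$

Interpolating these two bounds, and using $\|E\|_{L^2}\le C\|\sigma\|_{H^{-1}}$, we obtain
$$
\|\rho[g_3]\|_{L^2H^{-1}}\le C\varepsilon^{-c}\eta^{b^2}\|\sigma\|_{L^2H^{-1}}. \tag{7.9}
$$

**Step 4: closing the bootstrap.** Proposition 11 and (7.7)–(7.9) give
$$
\|\sigma\|_{L^2H^{-1}}\le C\varepsilon^{-5L-c}\big(\delta^{1/d'}+\eta^{b^2}\|\sigma\|_{L^2H^{-1}}\big).
$$
Choose $\ell$ with $b^2\ell>5L+c$. For small $\varepsilon$ the last term is then absorbed. By (7.5) and interpolation between $L^2$ and $C^{1/2}$,
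$$
\|\nabla\phi(t)\|_{L^\infty}\le C\varepsilon^{-c}\|\sigma(t)\|_{H^{-1}}^{1/(d+1)}. \tag{7.10}
$$
If $N$ is large, the integral in (7.2) is therefore at most $\eta/2$. By continuity, the solution exists on $[0,T]$, and (7.2) holds with $t_*=T$.

**Step 5: the estimates.** In the original variables, $F_{\rm a}$ differs from $F^\varepsilon$ by $O(\varepsilon\langle v\rangle^{-d'})$. This follows from (5.8) and $\chi=\operatorname{Im}(Ae^{-it/\varepsilon})+O(\varepsilon)$.

Test against a $1$-Lipschitz function vanishing at the origin. The contribution of $g$ is at most $CR\eta$ by (7.5), and that of the tail is at most $C\delta$ by (7.3). This proves the $W_1$ bound in (1.1).

By (7.4) and (7.5), $\|\sigma(t)\|_{H^{-d'}}\le C\varepsilon^{-2}\eta$, and so $\|\sigma(t)\|_{H^{-1}}\le C\varepsilon^{-c}\eta^{1/d'}$. If $\ell$ was chosen large enough, (7.10) gives $\|\nabla\phi(t)\|_{L^\infty}\le C$. Thus $\varepsilon\nabla U\circ\Theta=\nabla\psi+O(\varepsilon)$, which completes (1.1).

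Finally, $\mathcal Tg+E\cdot\nabla_wg=-E\cdot\nabla_wF_{\rm a}-S_{\rm a}$, and $\operatorname{div}_w\hat B$ is bounded. So $\|g(t)\|_{L^\infty}\le C(\|g(0)\|_{L^\infty}+\eta)$. Together with (5.9) and (7.3), this proves (1.2). ∎

## 8. Propagation of stability

For $k=|k|\xi\ne0$ and $c=i\lambda/|k|$, we have
$$
\kappa_\mu(\lambda,k)=-|k|^{-2}\mathcal P(c),\qquad\mathcal P(c)=\int\frac{\mu_\xi'(s)}{s-c}\,ds,\qquad\operatorname{Im}c>0 .
$$
The function $\mathcal P$ extends continuously to the real axis, where $\operatorname{Im}\mathcal P=\pi\mu_\xi'$. It satisfies $c^2\mathcal P(c)\to1$ at infinity, uniformly on bounded sets of regular profiles.

Suppose that
$$
\mathcal P(c)\notin[0,\infty)\ \text{ for }\operatorname{Im}c>0,\qquad\mathcal P(c)\ne0\ \text{ for }c\in\mathbb R, \tag{8.1}
$$
for every direction $\xi$. Then the profile is stable. By compactness, $c_0$ is uniform over a compact family of such profiles.

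**Proof of Proposition 3, case 1.** We first show that every regular log-concave profile satisfies (8.1). Its marginals are log-concave by Prékopa's theorem [Pr]. Let $s_0$ be a maximum point of $\mu_\xi$. Then
$$
-(c-s_0)\mathcal P(c)=\int\frac{-(s-s_0)\mu'_\xi(s)}{s-c}\,ds .
$$
The numerator is nonnegative, so this has positive imaginary part when $\operatorname{Im}c>0$. This excludes $\mathcal P(c)\in[0,\infty)$.

If $c$ is real and $\mu_\xi'(c)\neq0$, then $\mathcal P(c)$ is not real. If $\mu_\xi'(c)=0$, there are two possibilities. Either $c$ is a maximum point, and $\mathcal P(c)<0$. Or $\mu_\xi(c)=0$, and $\mathcal P(c)=\int\mu_\xi(s)(s-c)^{-2}ds>0$. So (8.1) holds.

In particular Theorem 1 applies to $F^{in}$. The solution is $F(t)=\varphi\big(H\circ(X,V)(0;t)\big)$. As $t\to0$, the flow tends to the identity in $C^2$ on compact sets. For small $|t|$, the function $H\circ(X,V)$ is therefore convex in $v$ on a fixed ball containing the support. Hence $F(t,x,\cdot)$ is log-concave.

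**Case 2.** We take $\vartheta=1$ to simplify notation. Penrose's criterion says that $\mathcal P(\mathbb R)$ does not meet $[0,\infty)$. This implies (8.1). Indeed, the argument principle excludes positive values in the upper half-plane, and the open mapping theorem then excludes zero. So Theorem 1 applies.

It remains to propagate Penrose's criterion. For $c$ in a bounded set, it persists by continuity. We show that there are no critical points with $|c|$ large, uniformly for small $|t|$.

We have $F(t)=F^{in}(X,V)$, with $V=v+O(|t|)$, $\partial_vV=\mathrm{Id}+O(|t|)$ and $\partial_vX=O(|t|)$. The hypotheses give
$$
\log F=-\tfrac12|v|^2+O(\langle v\rangle),\qquad\nabla_v\log F=-v+O(1+|t||v|).
$$
Let $c>0$ be large. The first relation gives $\mu_\xi(c)\ge e^{-c^2/2-Cc}$ and
$$\int_{|v'|>c}|v'|F(c\xi+v')\,dv'\le e^{-c^2+Cc}.$$
Hence $\int_{\xi^\perp}|v'|F(c\xi+v')\,dv'\le2c\,\mu_\xi(c)$. The second relation then gives
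$$
\mu_\xi'(c)\le\big(-c+C+C|t|c\big)\mu_\xi(c)<0 .
$$
Replacing $\xi$ by $-\xi$ handles negative $c$. ∎

**An example where stability is lost instantly.** Let $d=1$ and
$$F^{in}=(2\pi\vartheta(x))^{-1/2}e^{-v^2/2\vartheta(x)},$$
with $\vartheta>0$ smooth and nonconstant. These profiles are log-concave, hence stable, and Theorem 1 provides a solution.

Fix $x$ and a small $t>0$. Then $\partial_vX(0;t,x,v)\in[-2t,-t/2]$, and
$$
\partial_v\log F=\frac{\vartheta'(X)}{2\vartheta(X)^2}\,v^2\,\partial_vX+O(\langle v\rangle).
$$
As $v\to\infty$, the point $X$ winds around the circle. So $\partial_vF(t,x,c)>0$ for some arbitrarily large values of $c$.

Here $j[F]=0$, since it is independent of $x$ and momentum is conserved. Thus $\mathcal P(z)=z^{-2}+O(|z|^{-4})$ in the closed upper half-plane. On the segment from $c$ to $c+i$, the real part of $\mathcal P$ is positive, while its imaginary part passes from positive to negative. So $\mathcal P$ takes a positive real value there, and (P1) fails at every $x$ and every small $t>0$.
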